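\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\title{Markov models for Kolmogorov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
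\maketitle

\begin{abstract}
The shift of a stationary Markov chain with trivial tail is a Kolmogorov automorphism. In 2005 Vershik asked whether every Kolmogorov automorphism arises in this way. We show that it does: every aperiodic ergodic automorphism is isomorphic to a Markov shift whose past, future and two-sided tails all equal the Pinsker algebra. For $d\ge2$ countably many states suffice, and a single nearest-neighbour model realizes all free ergodic $\Z^d$-actions as Gibbs states whose tail is the Pinsker algebra. We also characterize the automorphisms that have a hyperbolic structure in Vershik's sense. Finally, we show that quasi-similarity to a prime Markov operator, and intrinsic randomness in the sense of Misra, Prigogine and Courbage, are both equivalent to the Kolmogorov property.
\end{abstract}

\section{Introduction}

\subsection{Motivation and related work}

\paragraph{Markov chains and Kolmogorov automorphisms.}
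A measure-preserving automorphism $T$ is a Kolmogorov automorphism, or K-automorphism, if it has no non-trivial factor of entropy zero. Equivalently, it is the shift of a stationary process with trivial tail. Any stationary process can be made Markov by taking its whole past as the state. That chain never forgets anything, so its future tail is the full $\sigma$-algebra. A \emph{Markov K-generator} is a representation of $T$ by a Markov chain whose past and future tails are both trivial.

Mixing chains with finitely many states are isomorphic to Bernoulli shifts \cite{FO}, and so are mixing chains with transition densities \cite{OS}. With singular transition probabilities more can happen. Kalikow's non-Bernoulli $T,T^{-1}$ transformation \cite{Kal} is the shift of the chain that records a random scenery as seen from a random walker. With this example in view, Vershik asked whether every K-automorphism has a Markov K-generator \cite[Section 3.3]{V3}.

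\paragraph{Equivalence of deterministic and random dynamics.}
A second way to relate $T$ to a Markov chain is to intertwine their operators. Misra, Prigogine and Courbage \cite{MPC} proposed this as an explanation of irreversibility. They consider changes of representation that lose no information and turn the dynamics into a Markov evolution converging to equilibrium. Systems that admit one are called \emph{intrinsically random}. All K-systems are intrinsically random \cite{GMC}. To our knowledge the converse was known only in the variant where the change of representation is a coarse-graining projection \cite{GGM}. See \cite{AGS} for related dilation results.

Vershik \cite{V1,V2} studied the two-sided version, called quasi-similarity. The Markov operators of interest here are \emph{prime}, meaning that they have no deterministic factor, and yet they do not mix. The first such operator is due to Rosenblatt \cite{Ros}. Vershik obtains further examples by composing $T$ with a measure-preserving blur along a homoclinic equivalence relation, and he calls the resulting data a \emph{hyperbolic structure}. He constructs one for every K-automorphism that has a countable generator with trivial two-sided tail, and a one-sided substitute for all K-automorphisms \cite{V2}. He asks which automorphisms have a hyperbolic structure \cite[Section 3.4]{V2}, and which are quasi-similar to a prime Markov operator \cite[Section 2.2]{V3}.

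\paragraph{Markov random fields.}
For $\Z^d$-actions the role of Markov chains is taken by Markov random fields. For such fields with finitely many states, the K-property implies a trivial tail \cite{HS}. Hoffman constructed Markov random fields that are K but not Bernoulli \cite{H1}, and a family of non-isomorphic ones \cite{H2}. This raises the question of which actions can occur.

\subsection{Contribution and outline}
The rest of Section 1 fixes notation and states the results from entropy theory that we use.

\paragraph{Representation by random substitutions.}
Our main tool is \textbf{Theorem \ref{thm:subst}}. It describes every free ergodic $\Z^d$-action by a nested sequence of labelled tilings. Each tile is subdivided according to its own label and to independent noise on its own sites. The point is that the subdivision rule is exact and does not look outside the tile. The noise comes from iterating Austin's weak Pinsker theorem \cite{Aus}.

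\paragraph{Markov K-generators.}
For $d=1$ we take as the state the list of all tiles that contain the present time. \textbf{Theorem \ref{thm:chain}} shows that this is a Markov chain whose tails equal the Pinsker algebra. In particular, every K-automorphism has a Markov K-generator. For finite entropy the state space is compact and each state has finitely many successors.

\paragraph{A universal nearest-neighbour model.}
For $d\ge2$ the content of a tile need only be stored along a sparse connected set. This gives a Markov random field with countably many states whose tail is the Pinsker algebra (\textbf{Theorem \ref{thm:field}}). The local rules and weights can be chosen independently of the action (\textbf{Corollary \ref{cor:universal}}). We make no claim about finite alphabets.

\paragraph{Hyperbolic structures and intrinsic randomness.}
\textbf{Theorem \ref{thm:equiv}} shows that each of the following is equivalent to the K-property: a hyperbolic structure with prime operator, quasi-similarity to a prime Markov operator, and intrinsic randomness. If primality is not required, then an ergodic automorphism has a hyperbolic structure exactly when its entropy is positive (\textbf{Proposition \ref{prop:positive}}).

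\paragraph{Relation to earlier techniques.}
The filtrations obtained by iterating Austin's theorem are studied by Benzoni \cite{Ben}, who also identifies their intersection. Lemma \ref{lem:filtration} is a minor variant. Making approximate codes exact by summable corrections is a standard device of Ornstein theory. Enforcing a substitution by local rules goes back to work on aperiodic tilings, see \cite{Moz}. Perturbing along a homoclinic relation is Vershik's idea, and he states in \cite[Section 1.2]{V1} that the resulting Markov shifts are K. For quasi-similarity between two \emph{automorphisms} we refer to \cite{FL,RT,Univ}. The last of these characterizes K-automorphisms as the Markov quasi-images of a Bernoulli shift. We do not use those results.

\subsection{Setting and notation}
Let $T=(T^g)_{g\in\Z^d}$ be a measure-preserving action on a standard non-atomic probability space $(X,\cA,\mu)$. For $d=1$ we identify it with the automorphism $T^1$, and free means aperiodic. All $\sigma$-algebras are taken modulo null sets. A \emph{factor} is an invariant sub-$\sigma$-algebra $\cF$, and $h(\cF)$ is its entropy. We write $\cF\otimes\cG$ for the join of two independent $\sigma$-algebras. The \emph{Pinsker algebra} $\Pi(T)$ is the largest factor of entropy zero, so that $T$ is K if and only if $\Pi(T)$ is trivial.

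A \emph{field} is a family of random variables $Z(g)=Z(0)\circ T^g$ with values in a standard Borel space. It is a \emph{generator} if $\sigma(Z)=\cA$. In that case $T$ is isomorphic to the shift equipped with the law of $Z$. The \emph{tail} of $Z$ is
\[
\cT(Z):=\bigcap_{V\subset\Z^d\text{ finite}}\sigma(Z|_{V^c}).
\]
For $d=1$ it contains the one-sided tails $\cT^\pm(Z):=\bigcap_m\sigma(Z(\pm n):n\ge m)$. For fields with values in a finite set we use the complete metric $\delta(p,q):=\mu(p(0)\ne q(0))$. We write $|g|$ for the maximum norm, $Q_N:=\{0,\dots,N-1\}^d$, and $\partial V$ for the set of sites outside $V$ that have a nearest neighbour in $V$.

\subsection{Entropy theory and the weak Pinsker property}

\begin{proposition}\label{prop:facts}
\leavevmode
\begin{enumerate}
\item[(i)] \emph{(Austin \cite{Aus})} If $T$ is free and ergodic and $\varepsilon>0$, then $\cA=\cF\otimes\cB$ for a factor $\cF$ with $h(\cF)<\varepsilon$ and a Bernoulli factor $\cB$, that is, a factor generated by an i.i.d.\ field.
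\item[(ii)] \emph{(\cite{OW})} Bernoulli actions with the same entropy, finite or infinite, are isomorphic.
\item[(iii)] \emph{(\cite{GTW})} If $T$ is ergodic and $\cA=\cF\otimes\cB$ for a free factor $\cF$ and a Bernoulli factor $\cB$, then $\Pi(T)\subset\cF$.
\item[(iv)] \emph{(Rokhlin lemma, \cite{OW})} Let $\cF$ be a free factor, $N\in\N$ and $\varepsilon>0$. There is $F\in\cF$ such that the sets $T^gF$, $g\in Q_N$, are disjoint and cover measure more than $1-\varepsilon$.
\item[(v)] \emph{(Rokhlin--Sinai, \cite[\S12]{Rok})} If $d=1$ and $Y$ is any generator, then $\Pi(T)\subset\cT^-(Y)\cap\cT^+(Y)$. Ergodicity is not needed.
\end{enumerate}
\end{proposition}

\subsection{Markov operators}
A \emph{Markov operator} between the $L^2$ spaces of two standard probability spaces is a linear map that preserves non-negativity, constants and integrals. It is a contraction and is given by transition probabilities. A Markov operator $P$ on $L^2(\nu)$ defines a stationary Markov chain $Y$ with marginal $\nu$ through $\E[f(Y(1))\mid Y(0)]=(Pf)(Y(0))$. For an automorphism $T$ we write $Uf=U_Tf:=f\circ T$.

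\begin{definition}[\cite{V1,V3}]
A Markov operator is \emph{dense} if it is injective and has dense range. Two Markov operators $P$ and $P'$ are \emph{quasi-similar} if $P\Lambda=\Lambda P'$ and $\Gamma P=P'\Gamma$ for some dense Markov operators $\Lambda$ and $\Gamma$. A $\sigma$-algebra $\cD$ is \emph{deterministic} for $P$ if $P$ maps $L^2(\cD)$ isometrically into itself. We call $P$ \emph{prime} if only the trivial $\sigma$-algebra is deterministic.
\end{definition}

The next fact is well known. We recall the argument, which we take from \cite{LPT}.

\begin{proposition}\label{prop:joining}
Let $T$ and $S$ be automorphisms and let $J$ be a Markov operator with $JU_T=U_SJ$. Then $J$ maps $L^2(\Pi(T))$ into $L^2(\Pi(S))$.
\end{proposition}
\begin{proof}
Draw $y$ from the invariant measure of $S$, and then draw $x_1,x_2,\dots$ independently from the transition probability of $J$ at $y$. The joint law is invariant under $S\times T\times T\times\cdots$. For bounded $f$ we have $Jf(y)=\lim_n\frac1n\sum_{i\le n}f(x_i)$ almost surely. If $f$ is $\Pi(T)$-measurable, the right side is measurable for a join of zero entropy factors. Hence $Jf$ generates a factor of entropy zero.
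\end{proof}

\section{Markov models of measure-preserving systems}

\subsection{Problem statement and definitions}
We first state the three properties in question. In each of them $d=1$.

\begin{definition}[Markov K-generator]
A \emph{Markov K-generator} is a generator $Y$ that is a Markov chain and for which $\cT^-(Y)$ and $\cT^+(Y)$ are trivial.
\end{definition}

\begin{definition}[Hyperbolic structure, {\cite[Condition H]{V2}}]\label{def:hyp}
A \emph{hyperbolic structure} consists of a $T$-invariant ergodic equivalence relation $\chi$ on $X$ and a Markov operator $\Phi$ on $L^2(\mu)$ with two properties.
\begin{enumerate}
\item For almost every $x$, the transition probability of $\Phi$ at $x$ is concentrated on the $\chi$-class of $x$ and is not a Dirac measure.
\item For $P:=U\Phi$, the weak limits
\begin{equation}\label{eq:wave}
\Lambda:=\lim_{n\to\infty}P^nU^{-n},\qquad \Gamma:=\lim_{n\to\infty}U^{-n}P^n
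\end{equation}
exist and are dense.
\end{enumerate}
We call the structure \emph{prime} if $P$ is prime.
\end{definition}

From \eqref{eq:wave} we get $P\Lambda=\Lambda U$ and $\Gamma P=U\Gamma$, so $P$ and $U$ are quasi-similar. In \cite[Theorem 2]{V2} primality is stated as a consequence of the other conditions. We list it separately, since with the definitions above it is not automatic (Section \ref{sec:single}).

\begin{definition}[Intrinsic randomness, \cite{MPC,GMC}]
The automorphism $T$ is \emph{intrinsically random} if there are Markov operators $\Lambda$ and $P$ on $L^2(\mu)$ such that $\Lambda$ is dense, $P\Lambda=\Lambda U^{-1}$, and $P^nf\to\int f\,d\mu$ in norm for every $f$. Here $U^{-1}$ is the operator that evolves densities.
\end{definition}

Our Markov models are built from the following objects, which make sense for every $d$.

\begin{definition}[Tilings and substitutions]
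A \emph{label set} is a finite set $A$ together with a cube $Q(a)=Q_{N(a)}$ for each $a\in A$, where $N(a)=1$ for at least one label. Put $N(A):=\max_aN(a)$. An \emph{$A$-tiling} of $D\subset\Z^d$ is a map $t:D\to A\sqcup\{*\}$ such that the \emph{tiles} $c+Q(t(c))$ with $t(c)\ne*$ partition $D$. The site $c$ is the \emph{corner} of its tile.

Let $A'$ be another label set and let $B$ be countable. A \emph{substitution} $\phi$ from $(A',B)$ to $A$ assigns to each $a\in A'$ and $b\in B^{Q(a)}$ an $A$-tiling $\phi(a,b)$ of $Q(a)$. For an $A'$-tiling $t$ of $\Z^d$ and $\beta\in B^{\Z^d}$, the $A$-tiling $\phi[t,\beta]$ is obtained by subdividing each tile $c+Q(a)$ according to $\phi(a,\beta(c+\cdot)|_{Q(a)})$.
\end{definition}

An \emph{$A$-tiling field} is a field that is almost surely an $A$-tiling of $\Z^d$. Being a tiling is a local condition, so these fields form a closed set for $\delta$. The tile of an $A'$-tiling that contains the origin has its corner in $-Q_{N(A')}$. Therefore, for $A'$-tiling fields $p,q$ and a $B$-valued field $\beta$,
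\begin{equation}\label{eq:lip}
\delta(\phi[p,\beta],\phi[q,\beta])\le N(A')^d\,\delta(p,q).
\end{equation}
Every corner of $t$ is also a corner of $\phi[t,\beta]$.

\subsection{Preliminary results}
From here to the end of Section \ref{sec:field}, $T$ is free and ergodic. Let $\cQ$ be the countable family that consists of all finitely supported rational probability vectors on $\N$ and one fixed probability vector of infinite entropy.

\begin{lemma}[Weak Pinsker filtration]\label{lem:filtration}
There are free factors $\cA=\cF_0\supset\cF_1\supset\cdots$ and i.i.d.\ fields $\beta_k$ with one-site laws $\pi_k\in\cQ$ such that
\begin{equation}\label{eq:split}
\cF_{k-1}=\cF_k\otimes\sigma(\beta_k)\quad(k\ge1),\qquad \bigcap_k\cF_k=\Pi(T).
\end{equation}
The support $B_k$ of $\pi_k$ is finite, unless $k=1$ and $h(\cA)=\infty$. If $h(\cA)>0$, then $|B_k|\ge2$ for all $k$.
\end{lemma}
\begin{proof}
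If $h(\cA)=0$, take $\cF_k=\cA$ and constant $\beta_k$. Otherwise suppose that $\cF_{k-1}$ is free and has positive entropy. By Proposition \ref{prop:facts}(i), $\cF_{k-1}=\cF'\otimes\cB$ with $\cB$ Bernoulli and $h(\cF')<\min\{1/(2k),h(\cF_{k-1})\}$. Thus $h(\cB)>0$.

Entropies of rational vectors are dense in $[0,\infty)$. So we can write $h(\cB)=H(\pi_k)+s$ with $\pi_k\in\cQ$, $H(\pi_k)>0$ and $0<s<1/(2k)$. By (ii), $\cB=\sigma(\beta_k)\otimes\cB'$ with $\cB'$ Bernoulli of entropy $s$. Put $\cF_k:=\cF'\otimes\cB'$. This factor is free because $\cB'$ is, and $0<h(\cF_k)<1/k$. Hence $\bigcap_k\cF_k\subset\Pi(T)$. The reverse inclusion follows from (iii).
\end{proof}

We fix such a filtration. Then $\cA=\cF_K\otimes\sigma(\beta_1)\otimes\dots\otimes\sigma(\beta_K)$ for every $K$.

\begin{lemma}[Bound on the tail]\label{lem:tail}
Let $Z$ be a field. Suppose that for every $K\ge1$ there is $r_K$ such that $Z(0)$ is measurable for $\cF_K\vee\sigma(\beta_k(g):k\le K,\ |g|\le r_K)$. Then $\cT(Z)\subset\Pi(T)$.
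\end{lemma}
\begin{proof}
Fix $K$ and put $\cG_n:=\cF_K\vee\sigma(\beta_k(g):k\le K,\ |g|>n)$. Since $\cF_K$ is invariant, $\cT(Z)\subset\bigcap_n\cG_n$. Let $f_1$ be bounded and $\cF_K$-measurable, and let $f_2$ be a bounded function of finitely many $\beta_k(g)$ with $k\le K$. For large $n$, independence gives $\E[f_1f_2\mid\cG_n]=f_1\E f_2$. Such products span a dense subspace of $L^2(\mu)$, so $\bigcap_n\cG_n=\cF_K$. Now use \eqref{eq:split}.
\end{proof}

\begin{lemma}[Approximate desubstitution]\label{lem:approx}
Let $q$ be an $\cF_k$-measurable $A$-tiling field, let $u$ be a finite-valued $\cF_{k+1}$-measurable field, and let $\varepsilon>0$. There are a label set $A'$, an $\cF_{k+1}$-measurable $A'$-tiling field $q'$, and a substitution $\phi$ from $(A',B_{k+1})$ to $A$ such that
\[
\sigma(u)\subset\sigma(q'),\qquad \mu(q'(0)\ne*)<\varepsilon,\qquad \delta(q,\phi[q',\beta_{k+1}])<\varepsilon .
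\]
\end{lemma}
\begin{proof}
Let $n:=N(A)$. By \eqref{eq:split}, after refining $u$, there are $r\in\N$ and a field $\tilde q$ with values in $A\sqcup\{*\}$ such that $\tilde q(0)$ is a function of $(u,\beta_{k+1})|_{[-r,r]^d}$ and
\[
\delta(q,\tilde q)<\frac{\varepsilon}{3(4n+1)^d}.
\]
Choose $N$ with $N^{-d}<\varepsilon/3$ and $2d(r+2n)/N<\varepsilon/3$. The Rokhlin lemma in $\cF_{k+1}$ gives a stationary family of disjoint translates of $Q_N$ that covers the origin with probability more than $1-\varepsilon/3$. Complete it to a tiling by singletons. Label each tile by its shape and by the pattern of $u$ on it. This defines $q'$, where $A'$ consists of all patterns on $Q_N$ and on $Q_1$. The first two claims follow.

We now define $\phi(a,b)$. The pair $(a,b)$ allows us to evaluate the rule for $\tilde q$ at every site $h$ with $h+[-r,r]^d\subset Q(a)$. Each value other than $*$ proposes a labelled tile with corner $h$. Keep the proposed tiles that lie in $Q(a)$ and meet no other proposed tile. Fill the rest of $Q(a)$ with singletons carrying a fixed label.

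Suppose that the $q'$-tile of the origin contains $[-r-2n,r+2n]^d$, and that $\tilde q=q$ on $[-2n,2n]^d$. This fails with probability less than $\varepsilon$. The $q$-tile of the origin is then proposed and lies inside the $q'$-tile. Any proposed tile that meets it has its corner in $[-2n,2n]^d$. It is therefore a $q$-tile, and hence the same tile. So this tile is kept, and $\phi[q',\beta_{k+1}](0)=q(0)$.
\end{proof}

\subsection{Representation by random substitutions}
We now remove the error in Lemma \ref{lem:approx} at all levels simultaneously.

\begin{theorem}\label{thm:subst}
For $k\ge1$ there are label sets $A_k$, $\cF_k$-measurable $A_k$-tiling fields $p_k$, and substitutions $\phi_k$ from $(A_{k+1},B_{k+1})$ to $A_k$, such that $A_1$ has a single label and
\begin{enumerate}
\item[(a)] $p_k=\phi_k[p_{k+1},\beta_{k+1}]$ almost surely,
\item[(b)] $\mu(p_k(0)\ne*)\le4^{1-k}$,
\item[(c)] $\cF_K=\sigma(p_k,\beta_k:k>K)$ for every $K\ge0$.
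\end{enumerate}
\end{theorem}
\begin{proof}
Let $(C_k)_{k\ge1}$ enumerate a countable dense subset of the measure algebra, with each member repeated infinitely often. We construct approximate tilings $q_k$ and tolerances $\eta_k>0$. Let $q_1$ be the tiling by singletons with one label, and let $\eta_1:=1$.

Suppose that $A_j,q_j,\eta_j$ are given for $j\le k$. Choose a finite-valued $\cF_{k+1}$-measurable field $u$ such that $C_k$ has distance less than $1/k$ from $\sigma(u,\beta_1,\dots,\beta_{k+1})$. Apply Lemma \ref{lem:approx} to $q_k$ and $u$ with
\[
\varepsilon_k:=4^{-k-1}\,\min_{j\le k}\eta_j\ \prod_{j\le k}N(A_j)^{-d}.
\]
This gives $A_{k+1}$, $q_{k+1}$ and $\phi_k$. The set $C_k$ is within $1/k$ of an event that depends on finitely many values of $q_{k+1},\beta_1,\dots,\beta_{k+1}$. So we can choose $0<\eta_{k+1}\le4^{-k-1}$ such that every $A_{k+1}$-tiling field $p$ satisfies
\begin{equation}\label{eq:robust}
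\delta(p,q_{k+1})\le\eta_{k+1}\quad\Longrightarrow\quad \operatorname{dist}\bigl(C_k,\sigma(p,\beta_1,\dots,\beta_{k+1})\bigr)\le2/k.
\end{equation}

For $m\ge1$ put $p^{(m)}_m:=q_m$, and for $k<m$ put $p^{(m)}_k:=\phi_k[p^{(m)}_{k+1},\beta_{k+1}]$. Each $p^{(m)}_k$ is an $\cF_k$-measurable $A_k$-tiling field. We have $\delta(p^{(m)}_m,p^{(m+1)}_m)<\varepsilon_m$, so \eqref{eq:lip} gives
\[
\delta\bigl(p^{(m)}_k,p^{(m+1)}_k\bigr)\le\varepsilon_m\prod_{j=k+1}^mN(A_j)^d\le4^{-m-1}\eta_k\qquad(m\ge k).
\]
Hence $p^{(m)}_k$ converges to an $\cF_k$-measurable tiling field $p_k$ with $\delta(p_k,q_k)\le\eta_k$. Passing to the limit with \eqref{eq:lip} gives (a). Claim (b) is trivial for $k=1$. For $k\ge2$ the probability in question is at most $\varepsilon_{k-1}+\eta_k\le2\cdot4^{-k}$.

Let $\cG_K:=\sigma(p_k,\beta_k:k>K)\subset\cF_K$. By \eqref{eq:robust}, $\cG_0=\cA$. By (a), it follows that $\cA=\cG_K\vee\sigma(\beta_1,\dots,\beta_K)$. The second $\sigma$-algebra is independent of $\cF_K$. Testing on products shows that $\E[f\mid\cF_K]$ is $\cG_K$-measurable for every $f\in L^2(\mu)$, which is (c).
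\end{proof}

\begin{definition}[Nodes]
A tile $c+Q(a)$ of $p_k$, together with its label $a$ and the pattern $b:=\beta_k(c+\cdot)|_{Q(a)}$, is a \emph{node} of level $k$ with corner $c$. Its \emph{type} is $v=(k,a,b)$, and its \emph{weight} is
\[
w(v):=\prod_{h\in Q(a)}\pi_k(b(h)).
\]
Every triple $(k,a,b)$ with $a\in A_k$ and $b\in B_k^{Q(a)}$ counts as a type. There are countably many types.
\end{definition}

\begin{corollary}\label{cor:tail}
If $Z(0)$ is a function of the nodes whose tiles contain the origin, then $\cT(Z)\subset\Pi(T)$.
\end{corollary}
\begin{proof}
The nodes of level greater than $K$ and the tiling $p_K$ are $\cF_K$-measurable. By (a), the remaining nodes at the origin are determined by $p_K$ and by the values of $\beta_1,\dots,\beta_K$ on the $p_K$-tile of the origin. Apply Lemma \ref{lem:tail} with $r_K=N(A_K)$.
\end{proof}

\subsection{Markov K-generators}

\begin{theorem}\label{thm:chain}
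Every aperiodic ergodic automorphism $T$ has a generator $Y$ that is a Markov chain with discrete transition probabilities and satisfies
\[
\cT^-(Y)=\cT^+(Y)=\cT(Y)=\Pi(T).
\]
If $T$ has finite entropy, then the state space is a countable product of finite sets and the transition probabilities have finite support. In particular, an automorphism has a Markov K-generator if and only if it is a K-automorphism.
\end{theorem}
\begin{proof}
Let $v_k(n)$ be the type of the level $k$ node whose tile contains $n$, and let $h_k(n)$ be the position of $n$ in that tile. Put
\[
Y(n):=\bigl(v_k(n),h_k(n)\bigr)_{k\ge1}.
\]
Each coordinate ranges over a countable set, which is finite if $T$ has finite entropy. The field $Y$ determines all $p_k$ and $\beta_k$, so it is a generator by Theorem \ref{thm:subst}(c). Proposition \ref{prop:facts}(v) and Corollary \ref{cor:tail} give
\[
\Pi(T)\subset\cT^\pm(Y)\subset\cT(Y)\subset\Pi(T).
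\]

It remains to prove the Markov property. For $K\ge1$ let $G_K$ be the event that the site $1$ is a corner of $p_K$ but not of $p_{K+1}$. Every site is a corner of $p_1$, and the sets of corners decrease with the level. So by Theorem \ref{thm:subst}(b) the events $G_K$ partition $X$. Each $G_K$ belongs to $\cF_K$. It also belongs to $\sigma(Y(0))$, since $Y(0)$ shows which tiles end at $0$.

On $G_K$, no tile of level at most $K$ contains both $0$ and $1$. Hence on $G_K$ the past $(Y(n))_{n\le0}$ agrees with a random variable that is measurable for
\[
\cH_K:=\cF_K\vee\sigma(\beta_k(n):k\le K,\ n\le0).
\]
Let $\xi_K:=(\beta_k(n):k\le K,\ 1\le n\le N(A_K))$, which is independent of $\cH_K$. On $G_K$ we have $Y(1)=f_K(Y(0),\xi_K)$ for a measurable map $f_K$. Indeed, above level $K$ the node stays the same and the position increases by one. The label $p_K(1)$ is read from the node of level $K+1$ through $\phi_K$. The new nodes of levels $K,\dots,1$ are then obtained from this label and $\xi_K$.

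Let $\psi$ be bounded and measurable, and put $\psi_K(y):=\E\,\psi(f_K(y,\xi_K))$. For every bounded function $F$ of the past, independence gives
\[
\E\bigl[1_{G_K}F\,\psi(Y(1))\bigr]=\E\bigl[1_{G_K}F\,\psi_K(Y(0))\bigr].
\]
Thus the conditional expectation of $\psi(Y(1))$ given the past is $\sum_K1_{G_K}\psi_K(Y(0))$, which is a function of $Y(0)$. The claims on the transition probabilities hold because $\xi_K$ takes countably many values, and finitely many if the entropy is finite.

K-automorphisms are aperiodic and ergodic, so they have Markov K-generators. The converse is Proposition \ref{prop:facts}(v).
\end{proof}

\subsection{Markov random fields in dimension $d\ge2$}\label{sec:field}

\begin{definition}[Nearest-neighbour model]
A \emph{nearest-neighbour model} consists of a countable set $\Sigma$ of states, a weight $w:\Sigma\to(0,1]$, and a set of allowed pairs of states for each coordinate direction. A \emph{filling} of a finite set $V$, given states on $\partial V$, is a pattern $\zeta\in\Sigma^V$ such that every edge meeting $V$ carries an allowed pair. The law of a $\Sigma$-valued field $Z$ is a \emph{Gibbs state} if, for every finite $V$, almost surely
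\begin{equation}\label{eq:gibbs}
\mu\bigl(Z|_V=\zeta\bigm|Z|_{V^c}\bigr)\ \propto\ 1\{\zeta\text{ is a filling for }Z|_{\partial V}\}\prod_{g\in V}w(\zeta(g)).
\end{equation}
In particular, $Z$ is then a Markov random field.
\end{definition}

We store a node only along a thin subset of its tile. For a type $v$ of level $1$ put $W(v):=\{0\}$. For $v=(k,a,b)$ with $k\ge2$ let $s:=2^k$. Start with the grid of all sites of $Q(a)$ in which all but at most one coordinate is divisible by $s$. Join each corner of $\phi_{k-1}(a,b)$ to this grid by decreasing its coordinates, one after the other, to multiples of $s$. The resulting set $W(v)\subset Q(a)$ is connected, and it contains $0$ and all these corners. The \emph{wire} of a node with type $v$ and corner $c$ is $c+W(v)$.

\begin{lemma}\label{lem:wires}
If $d\ge2$, then almost surely every site lies on only finitely many wires.
\end{lemma}
\begin{proof}
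Let $v=(k,a,b)$ with $k\ge2$. Write $N:=N(a)$, and let $m\ge1$ be the number of tiles of $\phi_{k-1}(a,b)$. The grid has at most $dN\lceil N/s\rceil^{d-1}$ sites. This is at most $ds$ if $N<s$. If $N\ge s$ it is at most $d2^{d-1}N^d/s$, because $d\ge2$. Each corner adds at most $ds$ sites, so
\[
|W(v)|\le d2^{d-1}N^d/s+2dsm .
\]
Take the expectation for the level $k$ node with corner at the origin, counting zero if there is none. By stationarity, the expectation of $|W(v)|$ is the probability that the origin lies on a wire of level $k$. Likewise, the expectation of $N^d$ is $1$, and that of $m$ is $\mu(p_{k-1}(0)\ne*)\le4^{2-k}$. The probability is therefore at most $(d2^{d-1}+32d)2^{-k}$, and the Borel--Cantelli lemma applies.
\end{proof}

\begin{theorem}\label{thm:field}
Let $d\ge2$. Every free ergodic $\Z^d$-action $T$ has a generator $Z$ with countably many states such that the law of $Z$ is a Gibbs state of a nearest-neighbour model and $\cT(Z)=\Pi(T)$.
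\end{theorem}
\begin{proof}
Let $Z(g)$ be the set of pairs $(v,g-c)$, where $v$ and $c$ are the type and corner of a node whose wire contains $g$. This set is finite by Lemma \ref{lem:wires}. Each node is recorded at its corner, so $Z$ is a generator. Corollary \ref{cor:tail} gives $\cT(Z)\subset\Pi(T)$.

Let $\Sigma$ consist of the finite sets $z$ of pairs $(v,h)$ with $h\in W(v)$ that contain at most one pair of each level and obey the following rule.
\begin{itemize}
\item[(R1)] For all $k\ge1$ and $a\in A_k$, the set $z$ contains a pair of the form $((k,a,b),0)$ if and only if it contains a pair $((k+1,a',b'),h)$ with $\phi_k(a',b')(h)=a$.
\end{itemize}
Put $w(z):=\prod_{(v,0)\in z}w(v)$. The allowed pairs of neighbouring states are given by a second rule, imposed for all $2d$ unit vectors $e$.
\begin{itemize}
\item[(R2)] If the state at $g$ contains $(v,h)$ and $h+e\in W(v)$, then the state at $g+e$ contains $(v,h+e)$.
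\end{itemize}
The field $Z$ obeys both rules. Since $W(v)$ is connected, (R2) forces every pair in a configuration to be part of a complete wire. A configuration that obeys the rules is thus determined by its nodes, that is, by the pairs $(v,0)$ and their locations.

Fix a finite set $V$. Let $D_K$ be the event that $Z|_{\partial V}$ contains no pair of level greater than $K$. These events lie in $\sigma(Z|_{V^c})$ and increase to $X$, so it suffices to prove \eqref{eq:gibbs} on $D_K$. We regard a filling as a configuration on $\Z^d$ by extending it with $Z|_{V^c}$.

\emph{Step 1: on $D_K$, no filling has a pair of level greater than $K$ in $V$.}
Otherwise take a pair in $V$ of maximal level $k>K$. Its wire is connected, meets $V$ and avoids $\partial V$, so it lies in $V$. By (R1), its corner carries a pair of level $k+1$. This contradicts maximality.

This applies in particular to $Z|_V$. So on $D_K$ the restriction $Z|_{V^c}$ determines all nodes of level greater than $K$. By Theorem \ref{thm:subst}(c),
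\begin{equation}\label{eq:outside}
C\cap D_K\in\sigma(Z|_{V^c})\qquad\text{for all }C\in\cF_K .
\end{equation}
Taking $C\in\Pi(T)$ and letting $K\to\infty$ gives $\Pi(T)\subset\sigma(Z|_{V^c})$. Since $V$ is arbitrary, $\cT(Z)=\Pi(T)$.

\emph{Step 2: reduction to finitely many independent variables.}
Let $R$ be the union of the tiles of $p_K$ that meet $V$. It is a finite $\cF_K$-measurable set. Let $\cH$ be generated by $\cF_K$ and $(\beta_k|_{R^c})_{k\le K}$. The nodes of level at most $K$ that record these values have their corners in $R^c\subset V^c$. Together with \eqref{eq:outside}, this shows that $Z|_{V^c}$ determines $\cH$ on $D_K$. We may therefore condition on $\cH$ as well.

Given $\cH$, the vector $\xi:=(\beta_k|_R)_{k\le K}$ has its product law. For each possible value $\xi'$, let $Z^{\xi'}$ be the configuration obtained by running the substitutions from level $K$ downwards with $\xi'$ in place of $\xi$. It obeys (R1) and (R2), and it determines $\xi'$. The tiles of each level $k\le K$ partition $R$. Hence the probability of $\xi'$ is the product of $w(v)$ over the nodes of $Z^{\xi'}$ that have level at most $K$ and corner in $R$.

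\emph{Step 3: on $D_K$, every filling equals some $Z^{\xi'}$.}
By Step 1, the filling has the same nodes as $Z$ above level $K$. Suppose that its nodes of level $k+1$ tile $\Z^d$. Their wires are complete and contain all corners of their subdivisions. By (R1), the corners and labels of its level $k$ nodes are then exactly those prescribed by $\phi_k$. So these nodes tile $\Z^d$ as well, and their patterns define a configuration $\beta'_k\in B_k^{\Z^d}$. This applies successively to $k=K,\dots,1$. The tiling of level $K$ is $p_K$, and the nodes with corner outside $R$ are those of $Z$. Hence $\beta'_k=\beta_k$ outside $R$, and the filling equals $Z^{\xi'}$ for $\xi'=(\beta'_k|_R)_{k\le K}$.

The fillings are therefore in bijection with those $\xi'$ for which $Z^{\xi'}$ agrees with $Z$ outside $V$. In the product of Step 2, the nodes with corner outside $V$ contribute the same factor for every filling. By Step 1, the remaining nodes contribute $\prod_{g\in V}w(\zeta(g))$. This proves \eqref{eq:gibbs}.
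\end{proof}

\begin{corollary}\label{cor:universal}
For each $d\ge2$, one nearest-neighbour model serves in Theorem \ref{thm:field} for all free ergodic $\Z^d$-actions. In particular, every free action with trivial Pinsker algebra is isomorphic to a tail-trivial Gibbs state of this model.
\end{corollary}
\begin{proof}
We let each label describe its own subdivision rule. Put $\mathsf A_1:=\cQ$, with all cubes equal to $Q_1$. Let $\mathsf A_{k+1}$ be the set of tuples $(i,N,\pi,\phi)$, where $i,N\in\N$, the vector $\pi\in\cQ$ has finite support $B$, and $\phi$ maps $B^{Q_N}$ to the $\mathsf A_k$-tilings of $Q_N$. The cube of such a label is $Q_N$. All these sets are countable. Define types, wires, weights and the rules (R1), (R2) as before, reading the noise law and the substitution from the label. This model does not depend on $T$.

For a given $T$, the sets $A_k$ embed into $\mathsf A_k$ by induction on $k$, where the index $i$ keeps distinct labels apart. The proof of Theorem \ref{thm:field} applies unchanged. The larger state space creates no new fillings, because Step 3 shows that all labels in a filling are prescribed from above by the $\phi_k$.
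\end{proof}

\subsection{Hyperbolic structures and quasi-similarity}\label{sec:blur}
We return to $d=1$. For an aperiodic ergodic $T$, let $E_{k,n}$ be the conditional expectation that integrates out the single coordinate $\beta_k(n)$ in the product $\cF_K\otimes\sigma(\beta_1)\otimes\dots\otimes\sigma(\beta_K)$. By \eqref{eq:split} it does not depend on the choice of $K\ge k$. These projections commute, and $UE_{k,n}U^{-1}=E_{k,n+1}$. A function fixed by all of them is $\cF_K$-measurable for every $K$, and hence $\Pi(T)$-measurable. For $t\ge0$ put
\[
L_{k,n}(t):=e^{-t}I+(1-e^{-t})E_{k,n},\qquad M_k(t):=\prod_{n\in\Z}L_{k,n}(t).
\]
The $L_{k,n}(t)$ are commuting self-adjoint Markov operators between $0$ and $I$, and $L_{k,n}(s)L_{k,n}(t)=L_{k,n}(s+t)$. Finite subproducts of a countable family of such operators form a decreasing net. So the infinite product converges strongly, in any order and grouping, to a self-adjoint Markov operator.

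Expand a function in the independent variables $(\beta_k(n))_n$. This gives an orthogonal decomposition indexed by the finite sets $F\subset\Z$, and $M_k(t)$ multiplies the component $F$ by $e^{-t|F|}$. Hence $M_k(t)$ is injective, and $M_k(t)\to I$ strongly as $t\to0$.

\begin{proposition}\label{prop:blur}
Every K-automorphism has a hyperbolic structure such that $\chi$ has countable classes, the limits \eqref{eq:wave} are strong, and $\|Pf\|<\|f\|$ and $\|P^*f\|<\|f\|$ for all non-constant $f$. In particular, $P$ and $P^*$ are prime.
\end{proposition}
\begin{proof}
Let $(f_i)$ be dense in $L^2(\mu)$. Choose $0<t_k\le2^{-k}$ such that $\|M_k(3t_k)f_i-f_i\|\le2^{-k}$ for all $i\le k$. Define
\[
\Phi:=\prod_{k\ge1}\prod_{n\in\Z}L_{k,n}\bigl(t_k2^{-|n|}\bigr).
\]
This operator resamples the coordinates $\beta_k(n)$ independently, with probabilities $1-\exp(-t_k2^{-|n|})$. These probabilities are summable, so almost surely only finitely many coordinates are resampled. With positive probability none is resampled, and with positive probability $\beta_1(0)$ changes. Thus the transition probabilities are not Dirac measures.

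Let $\rho_K$ be the factor map of $\cF_K$, and restrict to an invariant conull set on which the decompositions \eqref{eq:split} hold pointwise. Declare $x$ and $x'$ to be $\chi$-equivalent if, for some $K$, we have $\rho_K(x)=\rho_K(x')$ and the values of $\beta_1,\dots,\beta_K$ at $x$ and $x'$ differ in finitely many places. This is a $T$-invariant equivalence relation with countable classes, and $\Phi$ moves points within their classes. The indicator of a measurable union of classes is fixed by every $E_{k,n}$, so it is constant. Hence $\chi$ is ergodic.

Put $\Phi_m:=U^m\Phi U^{-m}=\prod_{k,n}L_{k,n}(t_k2^{-|n-m|})$. Then
\begin{equation}\label{eq:products}
P^nU^{-n}=\Phi_1\cdots\Phi_n,\qquad U^{-n}P^n=\Phi_{1-n}\cdots\Phi_0 .
\end{equation}
So the limits \eqref{eq:wave} exist strongly and are self-adjoint. Since $\sum_m2^{-|m|}=3$,
\[
\Lambda\Gamma=\Gamma\Lambda=\prod_{k\ge1}M_k(3t_k).
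\]
Suppose that this product annihilates $f$. Its first $K$ factors are injective, so $\prod_{k>K}M_k(3t_k)f=0$ for every $K$. This last product moves $f_i$ by at most $2^{-K}$ for $i\le K$, and therefore tends strongly to $I$. Hence $f=0$. It follows that $\Lambda$ and $\Gamma$ are injective. Being self-adjoint, they are dense.

Finally, if $\|\Phi f\|=\|f\|$, then each factor of $\Phi$ preserves the norm of $f$. This forces $E_{k,n}f=f$ for all $k$ and $n$, so $f$ is constant. The claims for $P=U\Phi$ and $P^*=\Phi U^{-1}$ follow.
\end{proof}

For the converse we show that an intertwiner cannot make the Pinsker algebra random. Ergodicity is not assumed here.

\begin{proposition}\label{prop:obstruction}
Let $T$ be an automorphism. Let $P$ on $L^2(\nu)$ and $\Lambda:L^2(\mu)\to L^2(\nu)$ be Markov operators with $P\Lambda=\Lambda U$. Then there is a $\sigma$-algebra $\cD$, deterministic for $P$, such that $\Lambda L^2(\Pi(T))\subset L^2(\cD)$.
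\end{proposition}
\begin{proof}
Let $Y$ be the stationary chain of $P$, and let $S$ be the shift on its path space. By Proposition \ref{prop:facts}(v), an event in $\Pi(S)$ belongs to both the past and the future of $Y$. By the Markov property it is conditionally independent of itself given $Y(0)$, so it belongs to $\sigma(Y(0))$. Write $\Pi(S)=Y(0)^{-1}\cD$. For $f\in L^2(\cD)$, the variable $f(Y(1))$ is $\Pi(S)$-measurable. It therefore equals $f'(Y(0))$ for some $f'\in L^2(\cD)$. Then $Pf=f'$ and $\|f'\|=\|f\|$, so $\cD$ is deterministic.

For $f\in L^2(\mu)$, the relation $P\Lambda=\Lambda U$ shows that $(\Lambda U^{-n}f)(Y(n))$, $n\ge0$, is a martingale. It is bounded in $L^2$, and we denote its limit by $Jf$. As a strong limit of Markov operators, $J$ is a Markov operator. Shifting the index gives $JU=U_SJ$, and the martingale property gives
\[
\E[Jf\mid Y(0)]=(\Lambda f)(Y(0)).
\]
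If $f\in L^2(\Pi(T))$, then $Jf$ is $\Pi(S)$-measurable by Proposition \ref{prop:joining}. Hence $(\Lambda f)(Y(0))=Jf$, and $\Lambda f\in L^2(\cD)$.
\end{proof}

\begin{theorem}\label{thm:equiv}
For an automorphism $T$ the following are equivalent.
\begin{enumerate}
\item[(a)] $T$ is a K-automorphism.
\item[(b)] $T$ has a Markov K-generator.
\item[(c)] $T$ has a prime hyperbolic structure.
\item[(d)] $U$ is quasi-similar to a prime Markov operator.
\item[(e)] $P\Lambda=\Lambda U$ for a prime Markov operator $P$ and an injective Markov operator $\Lambda$.
\item[(f)] $T$ is intrinsically random.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{thm:chain} gives (a)$\Leftrightarrow$(b), and Proposition \ref{prop:blur} gives (a)$\Rightarrow$(c). The implications (c)$\Rightarrow$(d)$\Rightarrow$(e) follow from the definitions. Under (e), Proposition \ref{prop:obstruction} shows that $\Lambda$ maps $L^2(\Pi(T))$ into the constants. Since $\Lambda$ is injective, $\Pi(T)$ is trivial, which is (a).

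The implication (a)$\Rightarrow$(f) is the theorem of Goldstein, Misra and Courbage \cite{GMC}. Under (f), let $\cD$ be deterministic for $P$ and let $f\in L^2(\cD)$. Then $\|f\|=\lim_n\|P^nf\|=|\int f\,d\mu|$, so $f$ is constant. Thus $P$ is prime and (e) holds for $T^{-1}$. Since $\Pi(T^{-1})=\Pi(T)$, we obtain (a).
\end{proof}

\begin{remark}[Continuous time]
If a flow is intrinsically random, then so is its time-one map, which is therefore a K-automorphism. A flow with this property is a K-flow \cite{Rud}. Together with \cite{GMC}, this shows that the intrinsically random flows are exactly the K-flows.
\end{remark}

\section{Examples}

\subsection{Failure of primality for a single-site blur}\label{sec:single}
The operator $\Phi$ in Proposition \ref{prop:blur} acts at every level and every site. Let $T$ be ergodic with positive entropy, and consider instead $\Phi:=L_{1,0}(1)$, which resamples only $\beta_1(0)$. Then $P=U\Phi$ agrees with $U$ on the functions measurable for $\cF_1\vee\sigma(\beta_1(n):n\ge1)$, and it maps this space into itself. So $P$ is not prime, even when $T$ is a Bernoulli shift. Nevertheless, $\Phi$ defines a hyperbolic structure.

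\begin{proposition}\label{prop:positive}
An ergodic automorphism has a hyperbolic structure, not necessarily prime, if and only if its entropy is positive.
\end{proposition}
\begin{proof}
Let the entropy be positive and take $\Phi=L_{1,0}(1)$. Its transition probabilities are not Dirac measures, since $|B_1|\ge2$. By \eqref{eq:products}, the limits \eqref{eq:wave} exist, are self-adjoint, and satisfy $\Lambda\Gamma=\Gamma\Lambda=M_1(1)$. Hence they are dense. Declare two points equivalent if their images in the factor $\cF_1$ lie on one orbit and their $\beta_1$-sequences differ in finitely many places. This relation is $T$-invariant, and $\Phi$ moves points within classes. A measurable union of classes is an invariant set in $\cF_1$, so the relation is ergodic.

Conversely, suppose that $T$ has entropy zero and a hyperbolic structure. Since $\Lambda$ has dense range, the $\sigma$-algebra $\cD$ of Proposition \ref{prop:obstruction} is all of $\cA$. Then $P$ and $\Phi$ are isometries. So every function has variance zero under almost every transition probability of $\Phi$. These are therefore Dirac measures, which Definition \ref{def:hyp} excludes.
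\end{proof}

\subsection{Non-Bernoulli systems}
Let $T$ be a K-automorphism that is not Bernoulli. By \cite{OS}, it has no Markov generator with transition densities, and in particular none with countably many states. The uncountable state space and the singular transition probabilities in Theorem \ref{thm:chain} are thus unavoidable.

This also explains the restriction $d\ge2$ in Theorem \ref{thm:field}. On the line, a connected wire has to cover the whole interval between the corners that it joins, and the estimate of Lemma \ref{lem:wires} fails. In higher dimensions the wires of high levels are so sparse that each site meets only finitely many of them.

\end{document}
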